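\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{point}[prop]{}
\newtheorem{Def}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\CC}{\mathbf C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\title{Sylvester rank functions and noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

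\begin{document}
\maketitle

\begin{abstract}
We amalgamate abelian categories whose objects have a real size. We deduce that every Sylvester rank function on an algebra over a field is induced from a von Neumann regular ring, which answers a question of Jaikin-Zapirain. For arbitrary rings we determine exactly when this happens. The same construction shows that a torsion-free group acting without inversions on a locally finite tree satisfies the Atiyah conjecture if its vertex stabilisers do. In particular the conjecture holds for the simple groups of Burger and Mozes.
\end{abstract}

\section{Introduction}
This paper aims to find out where \emph{Sylvester rank functions} come from. Such a function assigns a real number to each matrix over a ring and obeys the usual inequalities for ranks (see~\ref{pt rank}). By work of Cohn and Malcolmson~\cite{Cohn,Malcolmson}, those with integer values are induced by homomorphisms to division rings. Schofield~\cite{Schofield} proved that, on an algebra over a field, those with values in $\frac1n\ZZ$ are induced from simple Artinian rings. For real values the natural targets are von Neumann regular rings, and a rank function induced from such a ring is called \emph{regular}. The examples that come from von Neumann algebras or from limits of matrix algebras are regular, and Schofield also constructed regular rank functions on hereditary algebras. Jaikin-Zapirain~\cite{Survey} asked whether every Sylvester rank function on an algebra over a field is regular.

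We show in Proposition~\ref{prop regular} that the answer is yes, and that the target can be chosen simple and unit-regular. Over an arbitrary ring there is a single obstruction: a rank function is regular if and only if $\rk(p)=\rk(p^2)$ for every prime number $p$ (Proposition~\ref{prop all rings}). Both results rest on an amalgamation theorem. For rings it says that two rank functions which agree on a common subring always have a common extension (Corollary~\ref{cor rings}).

Amalgamation can also replace Galois theory in descent arguments, and this gives a second application. The \emph{Atiyah conjecture} for a torsion-free group $G$ predicts that the $\ell^2$-kernel of any matrix over $\CC G$ has integral von Neumann dimension. It is known, among other cases, for free groups and their elementary amenable extensions~\cite{Linnell} and for locally indicable groups~\cite{JL}. S\'anchez-Peralta~\cite{SP} showed that it passes to graphs of groups with finite edge groups. For infinite edge groups, Fisher and S\'anchez-Peralta~\cite{FSP} embed the group algebra in a division ring, but this does not determine the von Neumann dimensions. In Proposition~\ref{prop atiyah} we treat arbitrary edge groups of finite index in the vertex groups. This covers the simple groups of Burger and Mozes~\cite{BM}, which have neither non-trivial finite quotients nor surjections onto $\ZZ$. To our knowledge the conjecture was open for them.

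Our method has two steps, both with analogues for the \emph{noise systems} of Scolamiero, Chach\'olski, Lundman, Ramanujam and \"Oberg~\cite{Noise}, whose language we borrow. The first is to organise small objects into classes whose sizes add up under extensions, and to localise away the objects of size zero. The second is to repair an unstable count by taking its extreme value over the modifications of an object. In~\cite{Noise} this turns the rank into the feature counting invariant. Here it turns an Euler characteristic into a rank function. For vector spaces the resulting quantity is essentially Friedman's maximum excess~\cite{Friedman}, and it is close to the formula for the non-commutative rank in~\cite{FR}. Relations of this kind between $\ell^2$-kernels and shrunk subspaces, for free variables, appear in~\cite{MSY}. The passage from rank functions to categories of functors is modelled on Crawley-Boevey~\cite{CB}.

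\medskip
\paragraph{\em Organisation of the Paper.}
Section 2 collects the results we quote. Section 3 introduces noise in measured categories. In Section 4 we define the excess, and in Section 5 we use it to amalgamate. Section 6 characterises regular rank functions. Section 7 expresses the dimension of an $\ell^2$-kernel as a maximum, and Section 8 proves that this maximum is an integer. Section 9 lists what remains open. The Appendix (Section 10) proves a standard statement about finitely presented functors.

\section{Notation and Background}
\begin{point}\label{pt rank}
Rings and their homomorphisms are unital. A {\bf Sylvester rank function} on a ring $R$ assigns a real number $\rk(A)\geq0$ to each rectangular matrix $A$ over $R$, so that zero matrices have rank $0$, $\rk(1)=1$, and:
\[\rk(AB)\leq\min\{\rk A,\rk B\},\qquad
\rk\begin{pmatrix}A&C\\0&B\end{pmatrix}\geq \rk\begin{pmatrix}A&0\\0&B\end{pmatrix}=\rk A+\rk B.\]
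It is {\bf faithful} if only zero matrices have rank $0$. A ring with a Sylvester rank function is a {\bf ranked ring}.
\end{point}

\begin{point}\label{pt sylvester}
Categories are essentially small. A {\bf Sylvester function} on an additive category with cokernels assigns a real number $c(X)\geq0$ to each object, so that $c(X\oplus Y)=c(X)+c(Y)$ and
\[c(Z)\leq c(Y)\leq c(X)+c(Z)\]
whenever $Z$ is a cokernel of a morphism $X\to Y$. By~\cite{Malcolmson}, a Sylvester rank function on $R$ defines a Sylvester function on the category $\text{mod-}R$ of finitely presented right modules, by $c(\coker(A\colon R^m\to R^n))=n-\rk A$.
\end{point}

\begin{point}\label{pt regular}
A ring is {\bf regular} if for each $a$ there is $x$ with $axa=a$. It is {\bf unit-regular} if $x$ can always be chosen invertible. Over a regular ring the finitely generated projective modules form an abelian category in which all short exact sequences split. A regular ring $Q$ is unit-regular if and only if $\ker a\cong\coker a$ for each $a\colon Q\to Q$ (see~\cite[Chapters 1 and 4]{Goodearl}). A rank function on $R$ is {\bf regular} if there is a rank preserving homomorphism from $R$ to a regular ranked ring.
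\end{point}

\begin{point}\label{pt vn}
Let $L$ be a group. It acts on $\ell^2(L)^k$ from the left, and matrices over $\CC L$ act from the right. We write $\dim_L$ for the von Neumann dimension, and $\cU(L)$ for the algebra of operators affiliated to the group von Neumann algebra. This is a regular ring containing $\ell^2(L)$. We use the following facts (see~\cite[Chapters 1, 6 and 8]{Luck}).
\begin{enumerate}
\item For a bounded equivariant operator, the dimensions of the kernel and of the closure of the image add up to the dimension of the source. Induction to a larger group preserves the dimension. Restriction to a subgroup of finite index multiplies it by the index.
\item The assignment $W\mapsto\cU(L)W$ is a bijection from the closed invariant subspaces of $\ell^2(L)^k$ to the finitely generated submodules of $\cU(L)^k$. It takes closed sums to sums. It takes kernels and closed images under matrices over $\CC L$ to kernels and images. We transfer $\dim_L$ along it.
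\item If $L\leq G$, the sum of the subspaces $\cU(L)g\subset\cU(G)$ over distinct cosets $Lg$ is direct. It equals $\cU(G)$ if the index is finite.
\end{enumerate}
\end{point}

\begin{point}\label{pt division}
A torsion-free group $L$ {\bf satisfies the Atiyah conjecture} if $\dim_L\ker A$ is an integer for each matrix $A$ over $\CC L$. By~\ref{pt vn}(1) this property passes to subgroups. It holds if and only if the division closure $\cD(L)$ of $\CC L$ in $\cU(L)$ is a division ring (see~\cite{Linnell} and~\cite[Chapter 10]{Luck}).

In that case, for any $L'\leq L$ of finite index, $\cD(L)=\bigoplus_{L'g}\cD(L')g$. Indeed, if $L'$ is normal, the right side is a subring of $\cD(L)$ of finite dimension over $\cD(L')$. It is therefore a division ring, and it contains $\CC L$. The general case follows by passing to a normal subgroup of finite index contained in $L'$.
\end{point}

\section{Noise in measured categories}
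In this section we explain how a Sylvester function leads to an abelian category in which all noise of size zero has been removed.

\begin{Def}
A {\bf measured category} is an abelian category in which each object $X$ has a real {\bf size} $|X|\geq0$, additive on short exact sequences. It is {\bf reduced} if only zero objects have size $0$. A functor between measured categories is {\bf isometric} if it is exact and preserves sizes.
\end{Def}

The classes $\cS_\epsilon:=\{X\mid |X|\leq\epsilon\}$ satisfy the axioms of a noise system~\cite[Definition 6.1]{Noise}. They increase with $\epsilon$ and are closed under subobjects and quotients, and an extension of an object of $\cS_\epsilon$ by an object of $\cS_\tau$ lies in $\cS_{\epsilon+\tau}$. The Serre quotient by $\cS_0$ is a reduced measured category.

In a reduced category, an epimorphism between objects of equal size is an isomorphism. Counting sizes also shows that an additive functor from a measured category to a reduced one is isometric as soon as it preserves cokernels and sizes.

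\begin{point}\label{pt distance}
For subobjects $W$ and $W'$ of a common object, set:
\[d(W,W'):=|(W+W')/W|+|(W+W')/W'|=|W|+|W'|-2|W\cap W'|.\]
The sizes of $W$ and $W'$ differ by at most $d(W,W')$. More generally, let $\phi_1$ and $\phi_2$ be morphisms with a common target. Then the sizes of $\phi_1W_1+\phi_2W_2$ and $\phi_1W'_1+\phi_2W'_2$ differ by at most $d(W_1,W_1')+d(W_2,W_2')$. This is because the quotient of their sum by the second one is a quotient of $\bigoplus_i(W_i+W_i')/W_i'$, and symmetrically.
\end{point}

The next statement is proved in the Appendix.

\begin{prop}\label{prop envelope}
Let $c$ be a Sylvester function on $\cG$. There are a reduced measured category $\overline\cG$ and an additive functor $h\colon\cG\to\overline\cG$ with the following properties.
\begin{enumerate}
\item The functor $h$ preserves cokernels, and $|hX|=c(X)$.
\item Let $\cB$ be a reduced measured category. Any additive functor $T\colon\cG\to\cB$ that preserves cokernels and satisfies $|TX|=c(X)$ is isomorphic to $\overline Th$ for an isometric functor $\overline T$.
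\item If $\cG$ is linear over a commutative ring $k$, then so are $\overline\cG$ and $h$.
\item Suppose a group acts on $\cG$ by additive automorphisms that fix a zero object, each multiplying $c$ by a positive constant. Then it acts in the same way on $\overline\cG$, with the same constants, and $h$ is equivariant.
\end{enumerate}
\end{prop}

We call $\overline\cG$ the {\bf envelope} of $\cG$.

\begin{point}\label{pt end}
Let $E$ be an object of size $1$ in a reduced measured category. A matrix $A$ over $\End(E)$ is a morphism $E^m\to E^n$, and $\rk A:=|\im A|$ is a faithful Sylvester rank function. For the triangular inequality, note that the image of the triangular matrix projects onto $\im B$, with $\im A$ in the kernel.

For a ranked ring $R$, let $\cA_R$ be the envelope of $\text{mod-}R$, and let $E_R:=hR$. Since $h$ preserves cokernels, the homomorphism $R\to\End(E_R)$ preserves ranks.
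\end{point}

\section{The excess of a span}
Throughout this section, $F_1\colon\cC\to\cB_1$ and $F_2\colon\cC\to\cB_2$ are isometric functors. We want to measure the objects obtained by gluing an object of $\cB_1$ to an object of $\cB_2$ along an object of $\cC$.

A {\bf span} $\Gamma=(X,M_1,M_2)$ consists of objects $X$ in $\cC$ and $M_i$ in $\cB_i$, together with morphisms $\alpha_i\colon F_iX\to M_i$ for $i=1,2$. A morphism of spans is a triple of morphisms commuting with the $\alpha_i$. Spans form an additive category $\cG$, with cokernels formed componentwise.

The obvious count is:
\[\chi(\Gamma):=|M_1|+|M_2|-|X|.\]
It is not a Sylvester function, as it is negative on $(X,0,0)$ when $|X|>0$. We stabilise it by optimising over the modifications of $\Gamma$. For a subobject $Y\subset X$, set:
\[\Gamma/Y:=\big(X/Y,\ M_1/\alpha_1(F_1Y),\ M_2/\alpha_2(F_2Y)\big).\]

\begin{Def}
The {\bf excess} of $\Gamma$ is $\ex(\Gamma):=\sup\{\chi(\Gamma/Y)\mid Y\subset X\}$.
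\end{Def}

The choice $Y=X$ shows that $\ex(\Gamma)\geq0$. Clearly $\ex(\Gamma)\leq|M_1|+|M_2|$.

\begin{prop}\label{prop excess}
The excess is a Sylvester function on $\cG$.
\end{prop}
\begin{proof}
Let $\Gamma''=(X'',M_1'',M_2'')$ be a cokernel of $\Gamma'\to\Gamma$, where $\Gamma'=(X',M_1',M_2')$.

Take $Y''\subset X''$ and let $Y\subset X$ be its preimage. Then $X/Y\cong X''/Y''$, and the other two components of $\Gamma''/Y''$ are quotients of those of $\Gamma/Y$. Thus $\chi(\Gamma''/Y'')\leq\chi(\Gamma/Y)$, which gives $\ex(\Gamma'')\leq\ex(\Gamma)$.

Next take any $Y\subset X$. Let $Y'$ be its preimage in $X'$ and $Y''$ its image in $X''$. The following sequences are exact:
\[0\to X'/Y'\to X/Y\to X''/Y''\to0,\]
\[M_i'/\alpha_i'(F_iY')\to M_i/\alpha_i(F_iY)\to M_i''/\alpha_i''(F_iY'')\to0.\]
Hence $\chi(\Gamma/Y)\leq\chi(\Gamma'/Y')+\chi(\Gamma''/Y'')$, which gives $\ex(\Gamma)\leq\ex(\Gamma')+\ex(\Gamma'')$.

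Applied to a split sequence, this shows $\ex(\Gamma'\oplus\Gamma'')\leq\ex(\Gamma')+\ex(\Gamma'')$. Subobjects of the form $Y'\oplus Y''$ give the opposite inequality.
\end{proof}

\section{Amalgamation}
We keep the notation of the previous section. Let $\cB$ be the envelope of $\cG$ with respect to the excess. For $X$ in $\cC$, let $PX$ be the span $(X,F_1X,F_2X)$ whose structure morphisms are identities. Define functors to $\cB$ by:
\[j_1M:=h(0,M,0),\qquad j_2M:=h(0,0,M),\qquad JX:=h(PX).\]
The inclusions of $(0,F_1X,0)$ and $(0,0,F_2X)$ in $PX$ induce natural transformations $\iota_i\colon j_iF_i\to J$.

\begin{prop}\label{prop amalgam}
The functors $j_1$, $j_2$ and $J$ are isometric, and $\iota_1$ and $\iota_2$ are isomorphisms. For subobjects $W_i\subset F_iX$, regard $j_iW_i$ as a subobject of $JX$ via $\iota_i$. Then:
\[|j_1W_1\cap j_2W_2|=\sup_{Y\subset X}\big(|W_1\cap F_1Y|+|W_2\cap F_2Y|-|Y|\big).\]
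\end{prop}
\begin{proof}
We have $\ex(0,M,0)=|M|$ and $\ex(0,0,M)=|M|$. Since $\chi(PX/Y)=|X/Y|$, we also have $\ex(PX)=|X|$. So the three functors preserve sizes. They preserve cokernels as well, and hence are isometric.

The cokernel of $(0,F_1X,0)\to PX$ is $\Gamma=(X,0,F_2X)$. For every $Y$ we have $\chi(\Gamma/Y)=|F_2(X/Y)|-|X/Y|=0$. Thus $\Gamma$ is noise of size zero, and $h\Gamma=0$. It follows that $\iota_1$ is an epimorphism between objects of equal size, and so an isomorphism. The same holds for $\iota_2$.

The cokernel of $(0,W_1,W_2)\to PX$ is $(X,F_1X/W_1,F_2X/W_2)$. Therefore:
\begin{align*}
|X|-|j_1W_1+j_2W_2|&=\sup_Y\Big(\sum_{i=1,2}|F_iX/(W_i+F_iY)|-|X/Y|\Big)\\
&=|X|-|W_1|-|W_2|+\sup_Y\Big(\sum_{i=1,2}|W_i\cap F_iY|-|Y|\Big).
\end{align*}
It remains to use $|j_1W_1\cap j_2W_2|=|W_1|+|W_2|-|j_1W_1+j_2W_2|$.
\end{proof}

If $\cB_1=\cB_2$ and $F_1=F_2=F$, we call $\cB$ the {\bf double} of $\cB_1$ over $\cC$. Taking $W_1=W_2$ shows that the double detects how far a subobject is from coming from $\cC$:

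\begin{cor}\label{cor distance}
For any $W\subset FX$, in the double:
\[|W|-|j_1W\cap j_2W|=\inf\{d(W,FY)\mid Y\subset X\}.\]
\end{cor}

\begin{point}\label{pt natural}
If $\cC$, $\cB_i$ and $F_i$ are $k$-linear, then so are $\cG$, $\cB$ and the $j_i$.

Suppose instead that a group acts on $\cC$, $\cB_1$ and $\cB_2$ as in~\ref{prop envelope}(4), that each element $g$ multiplies all sizes by the same constant $\Delta(g)$, and that the $F_i$ are equivariant. Then the group acts on spans. As $g$ maps the subobjects of $X$ bijectively to those of $gX$, we have $\ex(g\Gamma)=\Delta(g)\ex(\Gamma)$. So the group acts on $\cB$, and $j_i$, $J$ and $\iota_i$ are equivariant.
\end{point}

\begin{cor}\label{cor rings}
Let $\phi_i\colon C\to R_i$, for $i=1,2$, be rank preserving homomorphisms of ranked rings. Then there are a ranked ring $S$ and rank preserving homomorphisms $\psi_i\colon R_i\to S$ such that $\psi_1\phi_1=\psi_2\phi_2$.
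\end{cor}
\begin{proof}
By~\ref{prop envelope}(2), the functors $M\mapsto h(M\otimes_CR_i)$ induce isometric functors $F_i\colon\cA_C\to\cA_{R_i}$. There are isomorphisms $F_iE_C\cong E_{R_i}$ under which $C$ acts through $\phi_i$. Apply Proposition~\ref{prop amalgam} and set $S:=\End(JE_C)$. The ring $R_i$ acts on $j_iE_{R_i}\cong JE_C$, and this preserves ranks by~\ref{pt end}. By naturality of $\iota_i$, both actions restrict to the action of $C$ given by $J$.
\end{proof}

\section{Regular rank functions}
A morphism in an abelian category is a regular element of its endomorphism ring once its kernel and its image have complements. We find these complements in the second half of a double.

\begin{prop}\label{prop regular}
Let $k$ be a commutative regular ring and $R$ a $k$-algebra. Then every Sylvester rank function on $R$ is regular. If $k$ is a field, the function is induced from a simple unit-regular $k$-algebra.
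\end{prop}
\begin{proof}
Let $\cC$ be the category of finitely generated projective $k$-modules. Define $F\colon\cC\to\cA_R$ by $FX:=h(X\otimes_kR)$. It is exact, since exact sequences in $\cC$ split. Setting $|X|:=|FX|$ makes it isometric. We identify $Fk$ with $E:=E_R$.

Form the double of $\cA_R$ over $\cC$ and let $R^+:=\End(Jk)$. By~\ref{pt end} and~\ref{pt natural}, this is a $k$-algebra with a faithful rank function, and $j_1$ gives a rank preserving homomorphism $R\to R^+$ of $k$-algebras.

Let $a$ be in $R$. The subobjects of $k$ in $\cC$ are the ideals $ek$ with $e$ idempotent, and $F(ek)=\im e$. As $e$ is central in $R$, the endomorphism $a$ preserves the decomposition $E=\im e\oplus\ker e$. Therefore:
\[|\im a\cap\im e|+|\ker a\cap\im e|-|\im e|=0.\]
By Proposition~\ref{prop amalgam}, $j_1(\im a)\cap j_2(\ker a)=0$ and $j_1(\ker a)\cap j_2(\im a)=0$. In both cases the sizes add up to $1$, so:
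\[Jk=j_1(\im a)\oplus j_2(\ker a)=j_1(\ker a)\oplus j_2(\im a).\]
Thus $j_1a$ maps $j_2(\im a)$ isomorphically onto $j_1(\im a)$. Let $x$ in $R^+$ be the inverse of this map on $j_1(\im a)$, and zero on $j_2(\ker a)$. Then $(j_1a)x(j_1a)=j_1a$.

Let $Q$ be the colimit of $R\to R^+\to R^{++}\to\cdots$. It is a regular $k$-algebra with a faithful rank function, and $R\to Q$ preserves ranks. This proves the first statement.

Assume now that $k$ is a field. Its only subobjects are $0$ and $k$, so the formula in~\ref{prop amalgam} becomes $|j_1W_1\cap j_2W_2|=\max\{0,|W_1|+|W_2|-1\}$. Let $e$ and $f$ be idempotents of $R$ with $\rk e\leq\rk f$. Then $j_1(\im e)\cap j_2(\ker f)=0$. Hence the projection onto $j_1(\im f)$ along $j_2(\ker f)$ is a monomorphism on $j_1(\im e)$. Composing it with $e$ gives an element of $fR^+e$ of rank $\rk e$.

The same argument applies at every stage. So for idempotents $e$ and $f$ of $Q$ with $\rk e\leq\rk f$, there is $y$ in $fQe$ with $\rk y=\rk e$. As the rank is faithful, $y\colon eQ\to fQ$ is a split monomorphism, and it is an isomorphism if $\rk e=\rk f$. For $a$ in $Q$, the modules $\ker a$ and $\coker a$ are isomorphic to right ideals generated by idempotents of rank $1-\rk a$. They are therefore isomorphic, and $Q$ is unit-regular.

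Finally, a non-zero ideal of $Q$ contains an idempotent $e$ with $\rk e>0$. We can split off copies of $eQ$ from $Q$ until what is left has rank at most $\rk e$, and so embeds as a summand in $eQ$. Thus $Q$ is a summand of $(eQ)^n$ for some $n$. This means $QeQ=Q$, and $Q$ is simple.
\end{proof}

Some hypothesis on the ring is needed:

\begin{example}[\cite{Schofield}]
On $\ZZ/4$, let $\rk A$ be half the length of the image of $A$. Then $\rk(2)=1/2$ and $\rk(4)=0$. In a regular ring, $2=2x2=4x$ for some $x$, which forces $\rk(2)=\rk(4)$. So this rank function is not regular.
\end{example}

This is the only kind of obstruction.

\begin{prop}\label{prop all rings}
A Sylvester rank function on a ring $R$ is regular if and only if $\rk(p)=\rk(p^2)$ for every prime number $p$.
\end{prop}
\begin{proof}
Necessity follows as in the example. For the converse, let $E:=E_R$ and $R':=\End(E)$. By~\ref{pt end} and Proposition~\ref{prop regular}, it suffices to find a regular subring $k$ in the centre of $R'$.

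The object $\ker p\cap\im p$ has size $\rk(p)-\rk(p^2)=0$. Hence $E=\ker p\oplus\im p$, and $p$ is invertible on $\im p$. Let $q_p$ be its inverse on $\im p$, extended by zero on $\ker p$. Every endomorphism of $E$ commutes with $p$, so it preserves both summands and commutes with $q_p$. Let $k$ be the subring generated by all the $q_p$.

The idempotents $1-pq_p$ are annihilated by distinct primes, so they are orthogonal. For a finite set $\Pi$ of primes, the subring generated by the $q_p$ with $p$ in $\Pi$ is therefore a quotient of $\ZZ[p^{-1}\mid p\in\Pi]\times\prod_{p\in\Pi}\ZZ/p$. Take an element of this product. If its first coordinate is not zero, add the prime factors of its numerator to $\Pi$. In the enlarged product each coordinate of the element is zero or a unit. Thus $k$ is regular.
\end{proof}

\section{Kernels and trees}\label{sec trees}
We now turn to von Neumann dimensions. In this section a group $G$ acts without inversions on a locally finite tree, with finitely many orbits. We write $G_v$ and $G_e$ for the stabilisers of vertices and edges. Any two of them are commensurable. We fix an invariant orientation, a vertex $o$, and sets $V_0$ and $E_0$ of representatives for the orbits of vertices and of edges.

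Let $A=\sum_bA_b\,b$ be an $n\times m$ matrix over $\CC G$, and let $Z\subset\ell^2(G)^n$ be the kernel of $x\mapsto xA$. Our aim is to compute $\dim_GZ$ from data over the stabilisers.

Choose $r$ such that $b^{-1}o$ is within distance $r$ of $o$ whenever $A_b\neq0$. For a vertex $v$ and an edge $e=vw$, set:
\[N_v:=\{g\in G\mid \text{dist}(go,v)\leq r\},\qquad O_v:=\{g\in G\mid go=v\},\qquad N_e:=N_v\cap N_w.\]
By local finiteness, $N_v$ and $O_v$ are finite unions of cosets $G_vg$, and $N_e$ is a finite union of cosets $G_eg$. For $g$ in $O_v$, the value $(xA)(g)=\sum_bx(gb^{-1})A_b$ depends only on $x|_{N_v}$. This defines a map
\[A_v\colon\ell^2(N_v)^n\to\ell^2(O_v)^m,\]
which is given by a matrix over $\CC G_v$.

A {\bf Hilbert family} $W$ is a choice of closed subspaces $W_v\subset\ker A_v$ such that $gW_v=W_{gv}$ for all $g$ and $v$. For $e=vw$, let $W_e$ be the closure of $W_v|_{N_e}+W_w|_{N_e}$. Define:
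\[f(W):=\sum_{v\in V_0}\dim_{G_v}W_v-\sum_{e\in E_0}\dim_{G_e}W_e.\]

\begin{prop}\label{prop tree}
The dimension $\dim_GZ$ is the maximum of $f(W)$ over all Hilbert families $W$.
\end{prop}
\begin{proof}
Consider the bounded equivariant operator between Hilbert sums
\[\delta\colon\bigoplus_v\ker A_v\to\bigoplus_e\ell^2(N_e)^n,\qquad(\delta x)_e:=x_w|_{N_e}-x_v|_{N_e},\]
where $e$ points from $v$ to $w$. For each $g$, the vertices $v$ with $g\in N_v$ form the ball of radius $r$ around $go$. These balls are connected and all have the same finite cardinality. It follows that $z\mapsto(z|_{N_v})_v$ is a positive multiple of an isometry from $Z$ onto $\ker\delta$.

For a Hilbert family $W$, the operator $\delta$ maps $\bigoplus_vW_v$ into $\bigoplus_eW_e$. These are finite sums of induced modules, and their dimensions are the two sums in $f(W)$. By~\ref{pt vn}(1), $\dim_GZ\geq f(W)$.

Now let $W_v$ be the closure of $Z|_{N_v}$. Then $W_e$ is the closure of $Z|_{N_e}$, and $\bigoplus_vW_v$ contains $\ker\delta$. Take $z$ in $Z$ and an edge $e$. Set $x_u:=z|_{N_u}$ for the vertices $u$ on the side of $e$ to which it points, and $x_u:=0$ for the others. Then $x$ lies in $\bigoplus_vW_v$, and $\delta x$ equals $z|_{N_e}$ at $e$ and vanishes at every other edge. Thus $\delta(\bigoplus_vW_v)$ is dense in $\bigoplus_eW_e$, and $\dim_GZ=f(W)$.
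\end{proof}

\section{The Atiyah conjecture}
We keep the notation of Section~\ref{sec trees}. We assume in addition that $G$ is torsion-free and that every $G_v$ satisfies the Atiyah conjecture. The subspaces $W_v$ in Proposition~\ref{prop tree} are defined analytically, so their dimensions could a priori be any real numbers. We use doubles to show that the maximum is attained by subspaces defined over the division rings $\cD(G_v)$.

\begin{point}{\bf Two measured categories.}
Let $\cL$ be the set of subgroups of finite index in vertex stabilisers. It is closed under conjugation and finite intersections, and $\cD(L)$ is a division ring for each $L$ in $\cL$. Set:
\[\mu(L):=[L:L\cap G_o]\,/\,[G_o:L\cap G_o].\]
Then $\mu(L)=[L:L']\mu(L')$ for $L'\leq L$ in $\cL$. Hence $\Delta(g):=\mu(gLg^{-1})/\mu(L)$ does not depend on $L$, and $\Delta(g)=1$ if $g$ fixes a vertex.

Let $N\subset G$ be a finite union of cosets $Lg$, with $L$ in $\cL$. Write $\cD(N)$ and $\cU(N)$ for the direct sums of the corresponding subspaces $\cD(L)g$ and $\cU(L)g$ of $\cU(G)$. By~\ref{pt vn}(3) and~\ref{pt division}, they do not change when $L$ is replaced by a smaller member of $\cL$. Define two categories:
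\begin{itemize}
\item An object of $\cC$ is a subset $Y$ of some $\cD(N)^k$ that is a left $\cD(L)$-subspace for some $L$ in $\cL$. A morphism is a map that is $\cD(L)$-linear for some $L$ in $\cL$. The size is $|Y|:=\mu(L)\dim_{\cD(L)}Y$.
\item An object of $\cH$ is a subset $W$ of some $\cU(N)^k$ that is a finitely generated left $\cU(L)$-submodule for some $L$ in $\cL$. A morphism is a map that is $\cU(L)$-linear for some $L$ in $\cL$. The size is $|W|:=\mu(L)\dim_LW$.
\end{itemize}
The sizes do not depend on $L$. Every finite diagram is defined over a single $L$, and shrinking $L$ is exact. So $\cC$ and $\cH$ are reduced measured categories. The group $G$ acts on both, by $Y\mapsto gY$ and $\phi\mapsto g\phi g^{-1}$, and $g$ multiplies sizes by $\Delta(g)$. The assignment $Y\mapsto\cU(L)Y\cong\cU(L)\otimes_{\cD(L)}Y$ does not depend on $L$ either. It is an equivariant isometric functor $\cC\to\cH$.
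\end{point}

\begin{point}{\bf Families.}
An {\bf extension} of $\cC$ is a reduced measured category $\cB$, with an action of $G$ that fixes a zero object and multiplies sizes by $\Delta$, together with an equivariant isometric functor $F\colon\cC\to\cB$. Both $\cC$ and $\cH$ are extensions. By~\ref{pt natural}, the double of an extension, with the functor $J$, is again an extension.

Let $X_v$ be the kernel of the matrix $A_v$ acting on $\cD(N_v)^n$, and let $X_e:=\cD(N_e)^n$. For an endpoint $v$ of $e$, let $\rho_{v,e}\colon X_v\to X_e$ be induced by the coordinate projection. These objects and morphisms of $\cC$ are permuted by $G$ in the same way as their indices.

A {\bf family} in an extension $\cB$ is a choice of subobjects $W_v\subset FX_v$ such that $gW_v=W_{gv}$ for all $g$ and $v$. For $e=vw$, set $W_e:=F\rho_{v,e}(W_v)+F\rho_{w,e}(W_w)$. Define:
\[f(W):=\sum_{v\in V_0}\frac{|W_v|}{\mu(G_v)}-\sum_{e\in E_0}\frac{|W_e|}{\mu(G_e)},\qquad\|W\|:=\sum_{v\in V_0}|W_v|.\]
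Both quantities are bounded independently of $\cB$ and $W$. Since $(W+W')_e=W_e+W'_e$ and $(W\cap W')_e\subset W_e\cap W_e'$, we have:
\begin{equation}\label{eq super}
f(W+W')+f(W\cap W')\geq f(W)+f(W').
\end{equation}

For a family $W$ in $\cH$, the subobject $W_v$ is invariant under $G_v$ and is a module over some $\cU(L)$, so it is a $\cU(G_v)$-module. By~\ref{pt vn}(2), the families in $\cH$ therefore correspond to the Hilbert families, with the same values of $f$.

Likewise, for a family $Y$ in $\cC$, the spaces $Y_v$ and $Y_e$ are vector spaces over $\cD(G_v)$ and $\cD(G_e)$, by~\ref{pt division}. Consequently $f(Y)$ is an integer.
\end{point}

\begin{prop}\label{prop descent}
Let $s$ be the supremum of $f$ over all families in all extensions of $\cC$. Then $s=f(Y)$ for a family $Y$ in $\cC$.
\end{prop}
\begin{proof}
For $\epsilon>0$, let $\nu(\epsilon)$ be the infimum of $\|W\|$ over all families $W$, in all extensions, with $f(W)>s-\epsilon$. As $\epsilon$ decreases to $0$, this increases to a finite limit $\nu$. Thus $\eta(\epsilon):=\nu+\epsilon-\nu(2\epsilon)$ tends to $0$.

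Fix $\epsilon$. Choose a family $W$ in an extension $\cB$ with $f(W)>s-\epsilon$ and $\|W\|<\nu+\epsilon$. In the double of $\cB$ over $\cC$, the families $j_1W$ and $j_2W$ have the same value of $f$ as $W$. Their sum has value at most $s$. By~\eqref{eq super}, $f(j_1W\cap j_2W)>s-2\epsilon$, and hence $\|j_1W\cap j_2W\|\geq\nu(2\epsilon)$. Corollary~\ref{cor distance} now gives, for each $v$ in $V_0$:
\[\inf\{d(W_v,FY)\mid Y\subset X_v\}<\eta(\epsilon).\]

We claim that some $G_v$-invariant subobject $Y_v\subset X_v$ satisfies $d(W_v,FY_v)<\eta(\epsilon)$. Write $\theta(Y):=d(W_v,FY)$. The formula $\theta(Y)=|W_v|+|Y|-2|W_v\cap FY|$ shows that:
\[\theta(Y+Y')+\theta(Y\cap Y')\leq\theta(Y)+\theta(Y'),\qquad\theta(gY)=\theta(Y)\ \text{ for }g\in G_v.\]
Every subobject of $X_v$ is a $\cD(L)$-subspace for some normal subgroup $L$ of finite index in $G_v$. Choose such an $L$ for which the infimum $\theta_0$ of $\theta$ over the $\cD(L)$-subspaces is less than $\eta(\epsilon)$. These subspaces are permuted by $G_v$, and they have finitely many possible dimensions. Let $q$ be the largest dimension for which the infimum over subspaces of that dimension is $\theta_0$. There is $\gamma>0$ such that $\theta\geq\theta_0+\gamma$ on all subspaces of larger dimension. Choose $Y_v$ of dimension $q$ with $\theta(Y_v)<\min\{\theta_0+\gamma/2,\eta(\epsilon)\}$. For $g$ in $G_v$:
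\[\theta(Y_v+gY_v)\leq2\theta(Y_v)-\theta_0<\theta_0+\gamma.\]
So $Y_v+gY_v$ has dimension at most $q$, and $gY_v=Y_v$. This proves the claim.

Setting $Y_{gv}:=gY_v$ defines a family $Y$ in $\cC$, with $d(W_{gv},FY_{gv})<\Delta(g)\eta(\epsilon)$. Only finitely many vertices enter the formula for $f$. By~\ref{pt distance}, there is therefore a constant $\kappa$, independent of $\epsilon$, such that:
\[f(Y)=f(FY)\geq f(W)-\kappa\eta(\epsilon)>s-\epsilon-\kappa\eta(\epsilon).\]
Thus $s$ is the supremum of $f$ over the families in $\cC$. On these $f$ takes integer values, so the supremum is attained.
\end{proof}

\begin{prop}\label{prop atiyah}
Let $G$ be a torsion-free group acting without inversions on a locally finite tree. If all vertex stabilisers satisfy the Atiyah conjecture, then so does $G$.
\end{prop}
\begin{proof}
Let $A$ be a matrix over $\CC G$. By~\ref{pt vn}(1), we may replace $G$ by the finitely generated subgroup over which $A$ is defined. Take a finite subtree containing a vertex and its images under the generators. The union of its translates is an invariant subtree with finitely many orbits. The stabilisers still satisfy the conjecture, so we are in the situation of this section.

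By Proposition~\ref{prop tree}, $\dim_G\ker A$ is the maximum of $f$ over the families in $\cH$. This maximum is at most $s$. It is also at least $s$, because the family $Y$ of Proposition~\ref{prop descent} maps to a family in $\cH$. Hence $\dim_G\ker A=f(Y)$, which is an integer.
\end{proof}

\begin{cor}\label{cor products}
Let $G$ act without inversions on locally finite trees $T_1,\ldots,T_d$, and assume that the diagonal action on the vertices of $T_1\times\cdots\times T_d$ is free. Then $G$ is torsion-free and satisfies the Atiyah conjecture.
\end{cor}
\begin{proof}
An element of finite order fixes a vertex in each tree, so it is trivial. The stabiliser of a vertex of $T_1$ acts freely on the vertices of $T_2\times\cdots\times T_d$. The claim follows from Proposition~\ref{prop atiyah} by induction on $d$, starting from the trivial group at $d=0$.
\end{proof}

\begin{example}
The case $d=1$ is Linnell's theorem for free groups of finite rank. The finitely presented simple groups of~\cite{BM} are amalgams of two such free groups over subgroups of finite index. By Proposition~\ref{prop atiyah}, they satisfy the Atiyah conjecture.
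\end{example}

\section{Future Directions}
\begin{point}
Local finiteness is what allows us to measure all the spaces $W_v$ and $W_e$ in one category on which $G$ acts. For edge groups of infinite index we would need doubles over $\cD(G_e)$ and $\cD(G_v)$ that are compatible with each other. We do not know how to construct them, and we make no claim about general graphs of groups.
\end{point}

\begin{point}
Doubling once gives a quasi-inverse to every element of the original ring, but it also creates new elements. It would be interesting to know when finitely many steps already produce a regular ring.
\end{point}

\section{Appendix: finitely presented functors}
We prove Proposition~\ref{prop envelope}. The material is standard (see~\cite{Auslander,Freyd} and, for integer values, \cite{CB}). We include it because we need real values.

\begin{point}{\bf Sizes.}
Write $h^X:=\Hom(X,-)$. Let $\cK$ be the category of functors from $\cG$ to abelian groups of the form $\Phi=\coker(h^Y\to h^X)$, for a morphism $u\colon X\to Y$. As $\cG$ has cokernels, $\cK$ is abelian and the functors $h^X$ are projective~\cite{Auslander,Freyd}. If $Z=\coker u$, there is a projective resolution:
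\[0\to h^Z\to h^Y\to h^X\to\Phi\to0.\]
Define $|\Phi|:=c(X)-c(Y)+c(Z)$. This is non-negative by~\ref{pt sylvester}. Given a second resolution of this length by $h^{Z'}$, $h^{Y'}$ and $h^{X'}$, the lemmas of Schanuel and Yoneda give $X\oplus Y'\oplus Z\cong X'\oplus Y\oplus Z'$. So $|\Phi|$ is well defined, and $|h^X|=c(X)$. By the horseshoe lemma the size is additive on short exact sequences.

Let $\overline\cG$ be the opposite of the Serre quotient $\cK/\cS_0$, and let $hX$ be the image of $h^X$. The Yoneda embedding takes cokernels to kernels, and the quotient functor is exact. This proves (1).
\end{point}

\begin{point}{\bf Extending functors.}
In $\cK^{\rm op}$ the objects $h^X$ are injective. So a functor $T$ as in (2) extends to a left exact functor on $\cK^{\rm op}$, which sends $\Phi$ to $\ker Tu$. Its derived functors are computed by the complex $TX\to TY\to TZ\to0$. They vanish, because $T$ preserves cokernels. The extension is therefore exact, and $|\ker Tu|=|\Phi|$. As $\cB$ is reduced, the extension annihilates $\cS_0$ and factors through $\overline\cG$. This proves (2).
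\end{point}

\begin{point}{\bf Naturality.}
Functor categories and Serre quotients inherit a $k$-linear structure, which proves (3). For (4), take the objects of $\cK$ to be the morphisms $u$ themselves, with $h^X$ represented by the morphism from $X$ to the fixed zero object. An additive automorphism $g$ of $\cG$ then acts on $\cK$ by $u\mapsto gu$. This is strictly compatible with composition of automorphisms and with $h$. If $g$ multiplies $c$ by a positive constant, it multiplies sizes by the same constant. In particular it preserves $\cS_0$, and so it acts on $\overline\cG$.
\end{point}

\end{document}
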